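\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\allowdisplaybreaks
\newtheorem{thr}{Theorem}
\newtheorem{proposition}[thr]{Proposition}
\newtheorem{lem}[thr]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\oD}{\overline\Delta}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\ev}{\mathrm{e}}
\newcommand{\od}{\mathrm{o}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sgn}{sgn}

\title{The point sets of diameter $2$ with the largest product of distances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Erd\H{o}s, Herzog and Piranian asked how large the product of the mutual distances of $n$ points of diameter $2$ can be. We prove that the regular $n$-gon is the only maximizer for every odd $n\ge10^{10}$, and for $n=7$ and $n=9$. For even $n$ we find the limit of the normalized maximum. For large even $n$ we show that the maximizer is unique and symmetric, and that its diameter graph is an $(n-3)$-cycle with three pendant edges. This proves all three parts of a conjecture of Cambie, Decadt, Dong, Hu and Tang for all sufficiently large $n$.
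\end{abstract}

\section{Introduction}

\subsection{Motivation}
For $P=\{z_1,\dots,z_n\}\subset\C$ let
\[
\Delta(P)=\prod_{i\ne j}|z_i-z_j|,
\]
the absolute discriminant of $\prod_j(z-z_j)$. Erd\H{o}s, Herzog and Piranian~\cite{EHP} asked for its maximum $\Delta_{\max}(n)$ over sets of diameter at most $2$; this is Erd\H{o}s Problem \#1045~\cite{Bloom}. We call a set attaining this maximum a \emph{maximizer}. Its \emph{diameter graph} joins the pairs at distance $2$.

\subsection{Normalization and benchmark configurations}
Put $\oD(P)=\Delta(P)/n^n$, without rescaling $P$, and $\oD_{\max}(n)=\Delta_{\max}(n)/n^n$. The $n$th roots of unity have $\oD=1$. Hence the regular $n$-gon of diameter $2$ has $\oD=1$ for even $n$, and
\[
\oD=\cos(\pi/2n)^{-n(n-1)}<e^{\pi^2/8}
\]
for odd $n$. For $6\mid n$, Cambie, Decadt, Dong, Hu and Tang~\cite{CDDHT} constructed polygons of diameter $2$ for which $\oD$ tends to
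\[
C_*=\frac{3^{9/4}}{8}\exp\Bigl(\frac{\pi^2-2\sqrt3\,\pi}{8}\Bigr)\approx1.304457.
\]

\subsection{Background and challenges}
Pommerenke~\cite{Pom} proved $\oD_{\max}(n)\le2^{O(n)}$. Danzer and Pommerenke~\cite{DP} gave a subexponential bound and showed that regular polygons of even order $n\ge4$ are not optimal. Refining an argument of Sothanaphan~\cite{Sot}, the authors of~\cite{CDDHT} proved $\liminf\oD_{\max}(n)\ge1.2685$ along even $n$. They also treated $n\le5$ and showed that the diameter graph of a maximizer is unicyclic or a caterpillar. Their Conjecture~4 predicts that a maximizer
\begin{itemize}
\item[(i)] is regular if $n$ is odd;
\item[(ii)] has an axis of symmetry if $n$ is even, and threefold rotational symmetry if $6\mid n$;
\item[(iii)] has as diameter graph a cycle $C_{n-3}$ with three pendant edges if $n$ is even.
\end{itemize}
We also recall an informal announcement, by B.~Hu, describing the maximizers under a diameter or perimeter constraint beyond an astronomically large threshold. We could neither confirm nor consult it, and no proof below relies on it. If the recollection is accurate, it has priority for the qualitative large-$n$ statements.

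The main difficulty is one of precision. Potential theory determines $\log\Delta_{\max}(n)$ up to $O(n)$. The difference between odd and even $n$ is of order $1$, and competing diameter graphs differ by order $n^{-2}$. A Taylor expansion at the regular polygon is not directly available, because the short chords are not known in advance to be close to their regular values. We control those chords by convexity instead.

\subsection{Main contributions}
Our first result is a sharp inequality in terms of the perimeter $L(P)$ of the convex hull. It is a discrete form of the classical bound of capacity by perimeter~\cite{PS}.

\begin{thr}\label{thr:per}
If $n\ge10^{10}$, then every set $P$ of $n$ points in the plane satisfies
\[
\oD(P)\le\Bigl(\frac{L(P)}{2n\sin(\pi/n)}\Bigr)^{n(n-1)},
\]
with equality only for regular $n$-gons.
\end{thr}

Second, we settle the odd case in an explicit range.

\begin{thr}\label{thr:odd}
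Let $n\in\{7,9\}$, or let $n\ge10^{10}$ be odd. Then $\oD_{\max}(n)=\cos(\pi/2n)^{-n(n-1)}$, and the regular $n$-gon is the only maximizer. Moreover, $\oD_{\max}(n)<e^{\pi^2/8}$ for every $n\ge10^{10}$.
\end{thr}

Third, the constant $C_*$ is optimal, and it is reached along all even orders.

\begin{thr}\label{thr:limit}
As $n\to\infty$ through even integers, $\oD_{\max}(n)\to C_*$.
\end{thr}

Finally, we describe the even maximizers.

\begin{thr}\label{thr:graph}
For every sufficiently large even $n$, the maximizer is unique up to congruence. Its diameter graph is a cycle $C_{n-3}$ with three pendant edges. The three leaves cut the boundary into arcs whose numbers of sides differ by at most one. The maximizer has an axis of symmetry, and if $6\mid n$ it is invariant under a rotation by $2\pi/3$.
\end{thr}

Besides standard potential theory and Hardy space theory~\cite{Ran,Dur}, we use two known facts.
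\begin{itemize}
\item The points of a maximizer are the vertices of a convex $n$-gon \cite[Proposition~7]{CDDHT}.
\item A convex polygon with at most $n$ vertices and diameter at most $2$ satisfies Reinhardt's inequality~\cite{Rei}
\begin{equation}\label{eq:rei}
L\le4n\sin(\pi/2n).
\end{equation}
\end{itemize}
Inequality~\eqref{eq:rei} is applied to $n=5$ in~\cite{CDDHT}. The second-order expansion in the chord quotients $\rho$ below is used for lower bounds in~\cite{Sot,CDDHT}.

\subsection{Organization and open conjectures}
Section~\ref{sec:per} proves Theorem~\ref{thr:per}, and Section~\ref{sec:small} completes the proof of Theorem~\ref{thr:odd}. Sections~\ref{sec:limit} and~\ref{sec:graph} prove Theorems~\ref{thr:limit} and~\ref{thr:graph}. An extremal property of the square wave is deferred to Appendix~\ref{app:wave}.

We do not prove the conjecture for every $n$. Part~(i) remains open for odd $n$ with $11\le n<10^{10}$, and our threshold in Theorem~\ref{thr:graph} is not explicit. We conjecture that Theorem~\ref{thr:per} holds for all $n\ge3$, which would give~(i) in full.

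\subsection{Notation}
Put $\delta=\pi/n$ and $\omega^x=e^{2i\delta x}$. For a sequence $v$ on $\Z/n\Z$ write
\[
\av v=\frac1n\sum_jv_j,\qquad\|v\|_2^2=\av{|v|^2},\qquad\hat v(m)=\av{v_j\omega^{-mj}},\qquad\nabla v_j=v_{j+1}-v_j.
\]
Frequencies $m$ range over $(-n/2,n/2]$. Asymptotic notation refers to $n\to\infty$ and is uniform in the vertex indices.

\section{A sharp bound in terms of the perimeter}\label{sec:per}
Throughout this section $n\ge10^{10}$.

\subsection{Localization}
We first show that a good configuration is close to the roots of unity.

\begin{lem}\label{lem:loc}
Suppose that the $n$ points of $P$ lie on the boundary of their convex hull, that $L(P)=2n\sin\delta$, and that $\oD(P)\ge e^{-2}$. Then, after a rigid motion, the points in counterclockwise order satisfy $|z_j-\omega^j|\le2.1\cdot10^{-4}$.
\end{lem}

\begin{proof}
Let $K$ be the closed $1/n$-neighbourhood of the hull. Its perimeter is at most $2\pi(1+1/n)$. Let $\mu$ be the average of the uniform probability measures on the circles $|z-z_j|=1/n$. By subharmonicity,
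\[
\iint\log|z-w|\,d\mu\,d\mu\ge n^{-2}(\log\Delta(P)-n\log n)\ge-2n^{-2}.
\]
After a translation, the exterior conformal map of $K$ is $f(\xi)=c\xi+O(1/\xi)$, where $c$ is the capacity. Write $f'=c(1+u)^2$ with $u=\sum_{k\ge2}u_k\xi^{-k}$. The perimeter of $K$ is then $2\pi c(1+\sum|u_k|^2)$.

The equilibrium measure $\mu_K$ is the image under $f$ of the uniform measure on $|\xi|=1$. The logarithmic energy of $\mu-\mu_K$ is $I=\log c-\iint\log|z-w|\,d\mu\,d\mu\ge0$. Therefore
\[
I+\log\Bigl(1+\sum|u_k|^2\Bigr)\le\frac1n+\frac2{n^2},\qquad|\log c|\le\frac1n.
\]
In particular $I$ and $\sum|u_k|^2$ are at most $1.01\cdot10^{-10}$. Integrate $2u+u^2$ termwise, using Cauchy--Schwarz for $u$ and Hardy's inequality for $u^2$. On $|\xi|=1$ this gives
\[
|f(\xi)/c-\xi|\le\frac{2\pi}{\sqrt6}\Bigl(\sum|u_k|^2\Bigr)^{1/2}+\pi\sum|u_k|^2<2.6\cdot10^{-5}.
\]
Put $\kappa=3\cdot10^{-5}$. It follows that $0$ is interior to the hull and that $|\arg(f(\xi)/\xi)|\le\kappa$. Both measures lie within $2/n$ of $\partial K$, so they are supported in the annulus $|\log|z||\le\kappa$.

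Let $\psi$ be the indicator of an arc, averaged over the rotations in $[-\kappa,\kappa]$. Its Fourier coefficients satisfy $|\hat\psi(k)|\le\min(1,1/k\kappa)/(\pi k)$ for $k\ge1$. Define $\Phi(z)=\psi(\arg z)$ on the annulus, and extend $\Phi$ harmonically to both sides. By Green's formula and Cauchy--Schwarz,
\[
\Bigl|\int\Phi\,d(\mu-\mu_K)\Bigr|^2\le\frac I{2\pi}\int_\C|\operatorname{grad}\Phi|^2
=4I\sum_{k\ge1}k(1+\kappa k)|\hat\psi(k)|^2\le\frac{56\,I}{\pi^2}<(2.4\cdot10^{-5})^2.
\]
Suppose an arc $J$ contains $N$ of the arguments of the points. Apply the last bound to $J$ enlarged by $\kappa+2/n$ at each end. This yields
\[
2\pi N/n\le|J|+6\kappa+4/n+2\pi\cdot2.4\cdot10^{-5}\le|J|+3.4\cdot10^{-4};
\]
the inequality is trivial if the enlarged arc covers the circle. Hence $\arg z_j-2j\delta$ has oscillation at most $3.4\cdot10^{-4}$. After a rotation it has modulus at most $1.7\cdot10^{-4}$, and the lemma follows.
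\end{proof}

\subsection{Factorization and second-order expansion}
Write a configuration as $z_j=\omega^j(1+U_j)$. For $1\le k<n$ define
\begin{equation}\label{eq:rho}
\rho_{j,k}=\rho[U]_{j,k}=\frac{\omega^{j+k}U_{j+k}-\omega^jU_j}{\omega^{j+k}-\omega^j}
=\frac{U_j+U_{j+k}}2+\frac{U_{j+k}-U_j}{2i}\cot k\delta,
\end{equation}
and put $g_j=\rho_{j,1}=X_j+iY_j$ with $X,Y$ real. Sums of functions of $\rho$ run over all $n(n-1)$ pairs $(j,k)$. Thus
\[
\log\oD(z)=\sum\log|1+\rho|,
\]
and the closed polygon $(z_j)$ has length $2n\sin\delta\,\av{|1+g|}$. For $U_j=\omega^{mj}$ we have
\begin{equation}\label{eq:mode}
\rho_{j,k}=\omega^{m(j+k/2)}\frac{\sin(m+1)k\delta}{\sin k\delta}.
\end{equation}
In particular $\av{\rho_{\cdot,k}}=\hat U(0)$. Also $\hat g(-1)=0$, so that $|\hat X(1)|=|\hat Y(1)|$. Conversely, every $g$ with $\hat g(-1)=0$ comes from a unique $U$ with $\hat U(-1)=0$.

We separate short chords from long ones by a weight. For $0\le\tau\le1/100$ let
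\[
\chi_k=\frac{\tau^2}{\sin^2k\delta+\tau^2},\quad
\Gamma_m=\frac1n\sum_{k=1}^{n-1}\frac{\sin^2mk\delta}{\sin^2k\delta+\tau^2},\quad
\Lambda_m=\Gamma_m-\Gamma_1,\quad\nu_m=\frac{\sin m\delta}{\sin\delta}.
\]
Comparison with an integral gives $\frac1n\sum_{k=1}^{n-1}\chi_k\le\tau$, and hence $\Gamma_1\ge0.98$. Set $c_m=\Lambda_m/(\nu_m^2-1)$ for $|m|\ge2$, set $c_{\pm1}=1/3$, and let $N(v)=\sum_{m\ne0}c_m|\hat v(m)|^2$.

\begin{lem}\label{lem:fourier}
For $2\le m\le n/2$ we have $0<\Lambda_m\le\min(m-1,1/2\tau)$ and $\Gamma_{m\pm1}\le3.1\Lambda_m$. For every $U$,
\begin{equation}\label{eq:norm}
\sum(1-\chi)|\rho|^2=n^2\sum_m\Gamma_{m+1}|\hat U(m)|^2.
\end{equation}
This is at least $0.98n^2\|U\|_2^2$ if $\hat U(-1)=0$. If $\hat U(0)=0$, it is at most $3.1n^2(N(X)+N(Y))$, and
\begin{equation}\label{eq:quad}
-\Re\sum(1-\chi)\rho^2=n^2\sum_{|m|\ge2}\Lambda_m\Re\bigl(\hat U(m)\hat U(-m)\bigr)
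=n^2\sum_{|m|\ge2}c_m\bigl(|\hat Y(m)|^2-|\hat X(m)|^2\bigr).
\end{equation}
The last two sums agree term by term, and \eqref{eq:quad} equals $n^2(N(Y)-N(X))$.
\end{lem}

\begin{proof}
The identities follow from~\eqref{eq:mode}, Parseval's formula and $\sin(m+1)x\sin(m-1)x=\sin^2mx-\sin^2x$. For $\tau>0$ write $\tau=\sinh a$ and $q=e^{-2a}$. Summing
\[
\frac1{\sin^2x+\tau^2}=\frac2{\sinh2a}\sum_{l\in\Z}q^{|l|}e^{2ilx}
\]
against $\sin^2mx$ over $x=k\delta$ gives
\[
\Gamma_m=\frac{(1-q^m)(1-q^{n-m})}{(1-q^n)\sinh2a},\qquad
\Lambda_m=\frac{q(1-q^{m-1})(1-q^{n-m-1})}{(1-q^n)\sinh2a}.
\]
The case $\tau=0$ is the limit, in which $\Gamma_m=m(n-m)/n$ and $\Lambda_m=(m-1)(n-m-1)/n$. The bounds on $\Lambda_m$ follow, and with them the lower bound for~\eqref{eq:norm}.

Since $q\ge0.98$, we get $\Gamma_{m+1}\le3.1\Lambda_m$ and $\Gamma_{m-1}\le1.03\Lambda_m$. Moreover $\nu_m^2-1=\nu_{m-1}\nu_{m+1}$ and $1\le\nu_{m+1}/\nu_{m-1}\le3$. Hence $\Gamma_{m\pm1}/\nu_{m\pm1}^2\le3.1c_m$; also $\Gamma_2/\nu_2^2\le3.1c_1$. As $|\hat g(m)|=|\nu_{m+1}\hat U(m)|$, this gives the upper bound for~\eqref{eq:norm}.
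\end{proof}

In place of Taylor's formula we use three inequalities that hold for every value of $\rho$. Let $\Psi(W)=|W|-\Re W$, a nonnegative convex function, and let $\phi(r)=r-1-\log r$. For $W=1+\rho\ne0$ put
\[
B=\Psi(W)-\phi(|W|)=\log|1+\rho|-\Re\rho,\qquad H=\Psi(W)+\phi(|W|).
\]

\begin{lem}\label{lem:point}
For every $W'\in\C$,
\[
H\ge\frac{|\rho|^2}{2(1+|\rho|)},\qquad
B+\tfrac13H\le2\Psi(W')+6|W-W'|^2,\qquad
B+\tfrac12\Re\rho^2\le|\rho|\min(|\rho|^2,2H).
\]
\end{lem}

\begin{proof}
Let $r=|W|$. The first inequality follows from
\[
|\rho|^2=(r-1)^2+2\Psi(W),\qquad\phi(r)\ge\frac{(r-1)^2}{2\max(1,r)}.
\]
For the second, let $e=W/r$ and $x=1-\Re e\in[0,2]$. Minimizing over $r$ gives $H=rx+\phi(r)\ge\log(1+x)\ge x/2=|e-1|^2/4$. Since $\Psi(W')\ge\Re((\bar e-1)W')$,
\[
\Psi(W)\le\Psi(W')+|e-1||W-W'|\le\Psi(W')+\tfrac13H+3|W-W'|^2.
\]
Now use $B=2\Psi(W)-H$. For the third, expanding gives
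\[
B+\tfrac12\Re\rho^2=\bigl[\tfrac12(r-1)^2-\phi(r)\bigr]+\Psi(W)(2-r-\Re W).
\]
The bracket is at most $|\rho|\min(\frac12(r-1)^2,\phi(r))$, and $2-r-\Re W\le2|\rho|$.
\end{proof}

\begin{proposition}\label{prop:exp}
Let the $z_j$ be distinct, let $\hat U(0)=\hat U(-1)=0$, and put $\eps=\av{|1+g|}-1=\av{\Psi(1+g)}$. If $0<\tau\le1/100$, $\theta>0$ and $8\|U\|_\infty^2\le\theta\tau^2$, then
\[
\log\oD(z)+\frac1{12}\sum\chi H\le-\frac12\Re\sum(1-\chi)\rho^2+(\theta+9\tau)\sum(1-\chi)|\rho|^2+2\tau n^2\eps.
\]
\end{proposition}

\begin{proof}
As $\hat U(0)=0$, we have $\log\oD(z)=\sum\chi B+\sum(1-\chi)B$.

For the first sum we may assume $k\le n/2$, since $\rho_{j,k}=\rho_{j+k,n-k}$. Let $\beta=\tan\delta\cot k\delta\in[0,1/k]$ and $W'_j=1+\beta\sum_{l=0}^{k-1}g_{j+l}$. This is a convex combination of $1$ and the $1+g_{j+l}$, so $\av{\Psi(W')}\le\eps$. By~\eqref{eq:rho},
\[
1+\rho_{j,k}-W'_j=\frac{U_j+U_{j+k}}2-\beta\sum_{l=0}^{k-1}\frac{U_{j+l}+U_{j+l+1}}2.
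\]
At a frequency $m\ne0$ the multiplier of the right-hand side has modulus $|\cos x-\alpha\sin x|$, where $x=|m|k\delta$ and $\alpha=\beta\cot|m|\delta\in[0,1/x]$. This is at most $1$ if $x\le\pi/2$, and at most $(1+4/\pi^2)^{1/2}$ otherwise. Lemmas~\ref{lem:point} and~\ref{lem:fourier} now give
\[
\sum\chi(B+\tfrac13H)\le\tau n^2(2\eps+8.5\|U\|_2^2)\le2\tau n^2\eps+9\tau\sum(1-\chi)|\rho|^2.
\]
For the second sum we claim that
\[
(1-\chi)(B+\tfrac12\Re\rho^2)\le\theta(1-\chi)|\rho|^2+\tfrac14\chi H.
\]
If $|\rho|\le\theta$, this is immediate from Lemma~\ref{lem:point}. Otherwise use $|\rho|\sin k\delta\le\|U\|_\infty$ and $1-\chi=\chi\tau^{-2}\sin^2k\delta$. They give $2(1-\chi)|\rho|H\le2\|U\|_\infty^2\chi H/(\theta\tau^2)\le\chi H/4$. Adding the two estimates completes the proof.
\end{proof}

\subsection{Stability}
We prove Theorem~\ref{thr:per} in a quantitative form, which we need again for even $n$.

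\begin{proposition}\label{prop:stab}
Let the points $z_j$ of $P$ lie in counterclockwise order on the boundary of their convex hull. Suppose that
\[
d(P):=n(n-1)\log\frac{L(P)}{2n\sin\delta}-\log\oD(P)\le2.
\]
Define $U$ by $(z_j-\hat z(0))/\hat z(1)=\omega^j(1+U_j)$. Then $d(P)\ge\frac1{10}n^2\eps+10^{-6}\sum H$.
\end{proposition}

\begin{proof}
The quantity $d(P)$ is invariant under similarities. Lemma~\ref{lem:loc} gives $\|U\|_\infty\le7\cdot10^{-4}$ and $\eps\le10^{-3}$. So Proposition~\ref{prop:exp} applies with $\tau=1/100$ and $\theta=1/20$. Since $3.1(\theta+9\tau)=0.434<\frac12$, Lemma~\ref{lem:fourier} yields
\begin{equation}\label{eq:NY}
\sum B+\frac1{12}\sum\chi H\le n^2\bigl(0.934\,N(Y)+0.02\,\eps\bigr).
\end{equation}

It remains to bound $N(Y)$ by $\eps$. For $2\le m\le n/2$ we have $\nu_m^2-1\ge2.99(m-1)$. Indeed $\nu_m^2\ge m^2-10^{-3}$ for $m\le10$, and $\nu_m\ge2m/\pi$ for larger $m$. Hence $c_m\le0.335$ and $c_m\nu_m^2\le50.4$ for all $m\ne0$, so
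\[
c_m\le\frac{0.39}{1+\nu_m^2/1000}.
\]
Choose $a\in(0,1)$ with $(1-a)^2=4000a\sin^2\delta$, and put $\tilde g_j=(1-a)\sum_{l\ge0}a^lg_{j+l}$. The multiplier of this average has squared modulus $(1+\nu_m^2/1000)^{-1}$. Summation by parts in~\eqref{eq:rho} gives
\[
|\tilde g_j|\le(1+(1-a)\cot\delta)\|U\|_\infty\le65\|U\|_\infty\le0.05.
\]
Using $(\Im W)^2\le2|W|\Psi(W)$ and Jensen's inequality, we obtain
\[
N(Y)\le0.39\av{(\Im\tilde g)^2}\le0.39\cdot2.1\av{\Psi(1+\tilde g)}\le0.82\,\eps.
\]
So the right-hand side of~\eqref{eq:NY} is at most $0.8n^2\eps$. The claim follows, because $d(P)=n(n-1)\log(1+\eps)-\sum B$ and $\chi_k\ge1/10001$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thr:per}]
By compactness, some $P$ maximizes $\Delta$ for a given value of $L(P)$. By the maximum modulus principle, none of its points is interior to the hull. Comparison with the regular polygon gives $d(P)\le0$. Proposition~\ref{prop:stab} then forces $H=0$ for all pairs, so $P$ is regular.
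\end{proof}

With~\eqref{eq:rei}, Theorem~\ref{thr:per} gives $\oD_{\max}(n)\le\cos(\delta/2)^{-n(n-1)}$, where equality is possible only for a regular polygon. This proves Theorem~\ref{thr:odd} for $n\ge10^{10}$.

\section{Extremal configurations for small $n$}\label{sec:small}
The two remaining cases of Theorem~\ref{thr:odd} follow from an inequality at each vertex. For $n=9$ we also compare mean squared chords by Fourier analysis, in the manner of L\"uk\H{o}~\cite{Luko}.

\begin{proposition}
For $n\in\{7,9\}$ the regular $n$-gon is the only maximizer.
\end{proposition}

\begin{proof}
Label a maximizer cyclically. Let $r_{j,k}$ be $|z_{j+k}-z_j|$ divided by the same distance in the regular $n$-gon of diameter $2$, and write $r_k=r_{\cdot,k}$. We must show that $\sum_{k<n/2}\av{\log r_k}\le0$. We know that $r_{(n-1)/2}\le1$, and $\av{r_1}\le1$ by~\eqref{eq:rei}.

For $n=9$, Parseval's formula expresses $\av{r_k^2}$ as a combination of the numbers $\sin^2mk\delta/\sin^2k\delta$, $1\le m\le4$, with nonnegative coefficients independent of $k$. For $k=3$ these numbers are $1,1,0,1$. For $k=1$ they are at least $1,3.53,6,8$, and for $k=4$ at least $1,0.12,0,0$. Hence $\av{r_3^2}\le0.26\av{r_1^2}+0.74\av{r_4^2}$, and
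\begin{equation}\label{eq:r3}
\av{\log r_3}\le\tfrac12\av{r_3^2-1}\le0.13\av{r_1^2-1}\qquad(n=9).
\end{equation}

At a vertex with exterior angle $\alpha$, write the two adjacent values of $r_1$ as $u(1\pm\sqrt t)$. By the law of cosines, the chord spanning this vertex has
\[
r_2=\frac u{\cos\delta}\Bigl(\cos^2\frac\alpha2+t\sin^2\frac\alpha2\Bigr)^{1/2}.
\]
Also $\av u\le1$, $\av{r_1^2}=\av{u^2(1+t)}$ and $\av{\log r_1}=\av{\log u+\frac12\log(1-t)}$.

For $n=7$ we use $2\log u\le2(u-1)$. For $n=9$ we have $u\le2.88$. Since $\phi(u)/(u-1)^2$ is decreasing, $\phi(u)\ge0.23(u-1)^2$, and so
\begin{align*}
2\log u+0.13\bigl(u^2(1+t)-1\bigr)-2.26(u-1)&\le t\bigl(0.13u^2-0.33(u-1)^2\bigr)\\
&\le0.215\,t\le-0.215\log(1-t).
\end{align*}
Together with~\eqref{eq:r3}, this shows in both cases that $\sum_{k<n/2}\av{\log r_k}\le\av{F(\alpha)}-\log\cos\delta$, where
\[
F(\alpha)=\max_{0\le t<1}\Bigl[a\log(1-t)+\tfrac12\log\bigl(\cos^2\tfrac\alpha2+t\sin^2\tfrac\alpha2\bigr)\Bigr].
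\]
Here $a=0.5$ for $n=7$, and $a=0.285$ for $n=9$.

If $\tan^2(\alpha/2)\le2a$, the maximum is attained only at $t=0$, and $F=\log\cos(\alpha/2)$ is strictly concave. For larger $\alpha$ we have $F=F(\pi)-2a\log\sin(\alpha/2)$, which is convex. The point $2\delta$ lies in the first range. At $\alpha=\pi$, the tangent at $2\delta$ exceeds $-0.645$ for $n=7$ and $-0.507$ for $n=9$. On the other hand,
\[
F(\pi)=a\log\frac{2a}{2a+1}-\frac12\log(2a+1)
\]
is less than $-0.693$ and $-0.514$, respectively. So $F$ lies below this tangent and touches it only at $2\delta$. As $\av\alpha=2\delta$, we get $\av{F(\alpha)}\le\log\cos\delta$. Equality forces $\alpha=2\delta$ and $t=0$ at every vertex.
\end{proof}

\section{The limit for even $n$}\label{sec:limit}
From now on $n=2h\to\infty$, and $\tau=0$ unless stated otherwise.

\subsection{Construction and diameter control}
Split a sequence into the parts $v^\ev_j=(v_j+v_{j+h})/2$ and $v^\od=v-v^\ev$, which carry its even and odd frequencies. We call $v$ \emph{antiperiodic} if $v=v^\od$. For a configuration $Z_j=\omega^j(1+U_j)$ with $\hat U(-1)=0$, put $\rho^\ev=\rho[U^\ev]$ and $\rho^\od=\rho[U^\od]$. Shifting $j$ by $h$ changes the sign of $\rho^\od$ only, so
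\begin{equation}\label{eq:sym}
\log\oD(Z)=\frac12\sum\log\bigl|(1+\rho^\ev)^2-(\rho^\od)^2\bigr|.
\end{equation}
Write $U^\ev=p+it$ with $p,t$ real, and set
\[
\zeta_j=\frac{Z_j-Z_{j+h}}2=\omega^j(1+U_j^\ev),\qquad y=\frac{Y^\od}{\tan(\delta/2)},\qquad\gamma=2-2\cos\delta\sim\delta^2.
\]
We call $Z_jZ_{j+h}$ a \emph{main diagonal} and $Z_jZ_{j+h+1}$ a \emph{cross diagonal}. For $1\le l<h$,
\begin{equation}\label{eq:chord}
Z_j-Z_{j+h+l}=\zeta_j+\zeta_{j+l}-2i\omega^{j+l/2}\sin(l\delta)\,\rho^\od_{j,l}.
\end{equation}
For $l=1$ this reads
\begin{equation}\label{eq:cross}
\omega^{-j-1/2}(Z_j-Z_{j+h+1})=2-\gamma(b_j-y_j)+iv_j,
\end{equation}
where
\[
b_j=1+\frac{\sin\delta\,\nabla t_j-\cos\delta\,(p_j+p_{j+1})}\gamma,\qquad
v_j=\cos\delta\,(t_j+t_{j+1})+\sin\delta\,(\nabla p_j-2X^\od_j).
\]
So if $Z$ has diameter at most $2$, then $p\le0$ and $|y|\le b$.

\begin{lem}\label{lem:other}
Suppose that $\|\zeta\|_\infty\le1$, $\|g\|_\infty=O(1/n)$ and $\|y\|_\infty\le1+o(1)$. Then, for large $n$, all chords other than the main and cross diagonals are shorter than $2$.
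\end{lem}

\begin{proof}
Adding up sides gives $\rho_{j,l}=\frac{\sin\delta}{\sin l\delta}\sum_{a=0}^{l-1}e^{i(2a-l+1)\delta}g_{j+a}$. So for any $U$ and $l\le h$,
\begin{equation}\label{eq:sup}
\|\rho\|_\infty\le\tfrac\pi2\|g\|_\infty,\qquad|\Im\rho_{j,l}|\le\|Y\|_\infty+\tfrac\pi2\sin(l\delta)\|X\|_\infty.
\end{equation}
In our case $\rho$ and $U$ are therefore $O(1/n)$, and $\zeta_j+\zeta_{j+l}=\omega^{j+l/2}(2\cos l\delta+O(1/n))$. The parallelogram law gives $|\zeta_j+\zeta_{j+l}|^2\le4-(4-o(1))\sin^2l\delta$. Hence, by~\eqref{eq:chord},
\[
|Z_j-Z_{j+h+l}|^2\le4-(4-o(1))\sin^2l\delta+(4+o(1))\,\delta\sin l\delta.
\]
This is less than $4$ for $2\le l<h$.
\end{proof}

For real sequences, and for real functions on $\R/2\pi\Z$ with its uniform probability measure, define respectively
\[
Q_n(\sigma)=\sum_{|m|\ge3\text{ odd}}c_m|\hat\sigma(m)|^2,\qquad
Q(\sigma)=\sum_{|m|\ge3\text{ odd}}\frac{|\hat\sigma(m)|^2}{|m|+1}.
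\]
Here $c_m=O(1/|m|)$, and $c_m\to1/(|m|+1)$ for fixed $m$. Put $A_n=\frac12n^2\tan^2(\delta/2)$, which tends to $\pi^2/8$. By~\eqref{eq:quad},
\begin{equation}\label{eq:odd}
-\frac12\Re\sum(\rho^\od)^2=A_nQ_n(y)-\frac{n^2}2Q_n(X).
\end{equation}

For a real antiperiodic sequence $e$, let $g^{[e]}$ be $i\tan(\delta/2)e$ plus the real sequence of frequencies $\pm1$ that makes the coefficient of frequency $-1$ vanish. This correction is $O(\av{|e|}/n)$. Let $U^{[e]}$ be the corresponding antiperiodic sequence $U$.

\begin{lem}\label{lem:model}
Uniformly over antiperiodic $\sigma$ with $|\sigma|\le1$, we have
$\log\oD_{\max}(n)\ge A_nQ_n(\sigma)-O(n^{-2})$.
\end{lem}

\begin{proof}
Take $U=U^{[\sigma]}$. Then $b=1$, $y=\sigma$ and $v=O(n^{-2})$. By~\eqref{eq:cross} and Lemma~\ref{lem:other}, the diameter is $2+O(n^{-4})$. So rescaling to diameter $2$ changes $\log\oD$ by $O(n^{-2})$. Before rescaling, \eqref{eq:sym} and~\eqref{eq:odd} give $\log\oD=A_nQ_n(\sigma)+O(n^{-2})$.
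\end{proof}

The best choice of $\sigma$ is the square wave $\sigma^*(x)=\sgn\sin3x$. The proof is in Appendix~\ref{app:wave}.

\begin{lem}\label{lem:wave}
If $|\sigma|\le1$ and $\sigma(x+\pi)=-\sigma(x)$, then $Q(\sigma)\le Q(\sigma^*)=8\pi^{-2}\log C_*$. Equality holds only for translates of $\sigma^*$.
\end{lem}

Sampling $\sigma^*$ in Lemma~\ref{lem:model} gives
\begin{equation}\label{eq:lower}
\liminf\oD_{\max}(n)\ge C_*.
\end{equation}

\subsection{The matching upper bound}
Label a maximizer $Z$ counterclockwise. Translate and rotate it so that $\hat Z(0)=0$ and $s=\hat Z(1)>0$. Then $\av t=0$ and $\av{|p|}=1-s$. We regard sequences as step functions on $\R/2\pi\Z$. The next proposition implies Theorem~\ref{thr:limit}.

\begin{proposition}\label{prop:limit}
Every sequence of maximizers with even $n\to\infty$ has a subsequence along which $\oD(Z)\to C_*$, $n^2(1-s)\to0$, $\|g\|_\infty\to0$, and $y$ converges weakly in $L^2$ to a translate of $\sigma^*$.
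\end{proposition}

\begin{proof}
\emph{A priori bounds.} By~\eqref{eq:rei} and $\oD(Z)\ge1$, we have $d(Z)\le\pi^2/8$. Let $\eps$ and $H$ refer to $Z/s$. Proposition~\ref{prop:stab} gives $\eps=O(n^{-2})$ and $\sum H=O(1)$. Theorem~\ref{thr:per} and~\eqref{eq:rei} give
\begin{equation}\label{eq:s}
1\le s(1+\eps)\le1/\cos(\delta/2).
\end{equation}
So $1-s=O(n^{-2})$. By Lemma~\ref{lem:point}, $\sum|\rho|^2=O(1)$ for $Z/s$, and hence for $Z$; the two sets of quotients differ by $O(n^{-2})$. It follows from Lemma~\ref{lem:fourier} and~\eqref{eq:rho} that $\|U\|_2=O(1/n)$, $\|U\|_\infty\to0$, $\|g\|_\infty=O(1)$, $\|g\|_2\to0$ and $\|\nabla t\|_2=o(\delta)$.

Since $Y^2\le2|1+g|\Psi(1+g)$, the sequence $Y/\tan(\delta/2)$ is bounded in $L^2$. Pass to a subsequence along which it converges weakly and $8(1-s)/\delta^2\to\lambda\ge0$. Dividing by $|1+g|^{1/2}$ does not change the weak limit. By~\eqref{eq:s}, $\eps\le(1+\lambda+o(1))\delta^2/8$. So the weak limit $y_\infty$ of $y$ satisfies the first of the inequalities
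\begin{equation}\label{eq:ylim}
\|y_\infty\|_2^2\le1+\lambda,\qquad\|(|y_\infty|-1)_+\|_1\le\lambda/4.
\end{equation}
The second follows from $|y|\le b$ and weak lower semicontinuity.

\emph{The limit of the quadratic term.} Fix small $\tau,\theta>0$ and apply Proposition~\ref{prop:exp} to $Z/s$. Its last two terms are $O(\tau+\theta)$. In~\eqref{eq:quad}, the frequencies $|m|>M$ contribute at most $O(1/M)$, since $\|Y\|_2=O(1/n)$. A fixed even frequency contributes at most $n^2\Lambda_m|\hat p(m)|^2/s^2=o(1)$, since $|\hat p(m)|\le1-s$. For fixed odd $m$ we use $c_m\le1/(|m|+1)+o(1)$. Also $\chi_1\to1$ and $n(n-1)\log s\to-\pi^2\lambda/8$. Letting $M\to\infty$ and then $\tau,\theta\to0$, we obtain
\begin{equation}\label{eq:upper}
\limsup\Bigl(\log\oD(Z)+\frac1{12}\sum_jH_{j,1}\Bigr)\le\frac{\pi^2}8\bigl(Q(y_\infty)-\lambda\bigr).
\end{equation}

\emph{Truncation.} The left-hand side is nonnegative, and $Q(y_\infty)\le(1+\lambda)/4$. Hence $\lambda\le1/3$. Let $\sigma$ be $y_\infty$ truncated to $[-1,1]$. The convolution kernel of $Q$ has $L^2$ norm $(\pi^2/12-1/2)^{1/2}<0.57$. So by~\eqref{eq:ylim},
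\[
Q(y_\infty)-Q(\sigma)\le0.57\,\|y_\infty-\sigma\|_1\|y_\infty+\sigma\|_2\le\lambda/3.
\]
By Lemma~\ref{lem:wave}, the right-hand side of~\eqref{eq:upper} is at most $\log C_*-\pi^2\lambda/12$. Comparing with~\eqref{eq:lower}, we find that $\oD(Z)\to C_*$, that $\lambda=0$, that $y_\infty=\sigma$ is a translate of $\sigma^*$, and that $\sum_jH_{j,1}\to0$. The last statement gives $\|g\|_\infty\to0$.
\end{proof}

\section{On the structure of even maximizers}\label{sec:graph}
It suffices to prove each assertion of this section along a subsequence of an arbitrary sequence of maximizers. So we assume the conclusions of Proposition~\ref{prop:limit}, and relabel cyclically so that $y\to\sigma^*$ weakly. Define
\[
K(l)=\sum_{|m|\ge3\text{ odd}}c_m\omega^{ml},\qquad(K*e)_j=\frac1n\sum_lK(l)e_{j+l},\qquad V=K*y.
\]
Then $Q_n(y)=\av{Vy}$. From $c_m=O(1/|m|)$ we get $\|K*e\|_\infty=O(\|e\|_2)$ and $\|\nabla V\|_2=O(1/n)$. For the same reason $V_j-V^*(2j\delta)\to0$ uniformly, where
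\[
V^*(x)=\frac4\pi\sum_{r\ge1\text{ odd}}\frac{\sin3rx}{r(3r+1)}.
\]
This is the mean of the harmonic extension of $\sigma^*$ along a radius, so it has the sign of $\sigma^*$. Also $\|V^*\|_\infty<0.57$, so $\|V\|_\infty\le0.6$ for large $n$.

\subsection{Sharp estimates}
By~\eqref{eq:cross}, the constraint on the cross diagonal $Z_jZ_{j+h+1}$ is
\[
y_j\le b_j^*:=b_j-\frac{2-\sqrt{4-v_j^2}}\gamma,
\]
with equality exactly when it has length $2$.

\begin{lem}\label{lem:sharp}
We have $\|g\|_\infty=O(1/n)$ and
\[
\sum|\rho^\ev|^2=O(n^{-2}),\qquad\sum_j\bigl(|p_j|+t_j^2+v_j^2\bigr)=O(n^{-3}),\qquad\sum_j(b_j^*-1)^2=O(n^{-2}).
\]
\end{lem}

\begin{proof}
Let $\sigma=\sgn V$. Let $g'$ be $g^\od-i\tan(\delta/2)\sigma$ with the frequencies $\pm1$ removed, and let $\rho'$ be its chord quotients. Since $|\hat X(1)|=|\hat Y(1)|=O(1/n)$, we have $\|\rho^\od-\rho'\|_\infty=O(1/n)$ by~\eqref{eq:sup}. Put
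\[
R=\sum|\rho[t]|^2+\sum|\rho'|^2,\qquad S=n^2(1-s)=o(1).
\]
By~\eqref{eq:norm} and $|\hat p(m)|\le1-s$, we have $\sum|\rho[p]|^2\le S^2$.

As $\|\rho\|_\infty\to0$, we may expand~\eqref{eq:sym} to second order. The error is of order $\sum(|\rho^\ev|^3+|\rho^\ev||\rho^\od|^2+|\rho^\od|^4)$. With~\eqref{eq:odd} this gives
\[
\log\oD(Z)=-S+\frac12\Re\sum\rho[t]^2+A_nQ_n(y)-\frac{n^2}2Q_n(X)+E,
\]
where $E=o(R+S)+O(n^{-1}\sqrt{R+S}+n^{-2})$.

From $|y|\le b$ we get $Q_n(y)\le\av{V\sigma}+\av{|V|(b-1)}$. Since $2\av{V\sigma}=Q_n(y)+Q_n(\sigma)-Q_n(y-\sigma)$, this says that
\[
Q_n(y)\le Q_n(\sigma)-Q_n(y-\sigma)+2\av{|V|(b-1)}.
\]
Summing the term with $\nabla t$ by parts,
\[
2A_n\av{|V|(b-1)}\le(0.3+o(1))S+O(n\|\nabla V\|_2\|t\|_2)\le0.4S+O(n^{-1}\sqrt R).
\]
By Lemma~\ref{lem:fourier},
\[
-\frac12\Re\sum\rho[t]^2+A_nQ_n(y-\sigma)+\frac{n^2}2Q_n(X)\ge\frac R{6.2}.
\]
Altogether,
\[
\log\oD(Z)\le A_nQ_n(\sigma)-\tfrac17(R+S)+O(n^{-1}\sqrt{R+S}+n^{-2}).
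\]
Lemma~\ref{lem:model} now forces $R+S=O(n^{-2})$. This gives the bounds on $g$, $\rho^\ev$, $p$ and $t$, and also $\sum_j(\nabla t_j)^2=O(n^{-4})$ by~\eqref{eq:rho}. The bounds on $v$ and $b^*$ follow from their definitions.
\end{proof}

These estimates let us change $y$ at a few places. Let $e$ be antiperiodic and supported on at most two antipodal pairs, with $|e|:=\|e\|_\infty\le3$. Let $Z[e]$ correspond to $U+U^{[e]}$. This keeps $\zeta$ and $b$, replaces $y$ by $y+e$, and changes each $v_j$ by $O(|e|n^{-3})$.

The quotients $\rho[U^{[e]}]$ are $O(1/n)$, and the sum of their squared moduli is $O(|e|^2/n)$. In~\eqref{eq:sym}, the derivative of $\log((1+\rho^\ev)^2-x^2)+x^2$ is $O(n^{-1}(|\rho^\ev|+n^{-2}))$ for $x=O(1/n)$. So Cauchy--Schwarz and~\eqref{eq:odd} give
\begin{equation}\label{eq:change}
\log\oD(Z[e])-\log\oD(Z)=A_n\bigl(Q_n(y+e)-Q_n(y)\bigr)+O(|e|n^{-5/2}).
\end{equation}
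If $y+e\le b^*$, then $Z[e]$ has diameter at most $2+O(|e|n^{-9/2})$, by~\eqref{eq:cross} and Lemma~\ref{lem:other}. Rescaling and using the maximality of $Z$, we conclude that
\begin{equation}\label{eq:local}
y+e\le b^*\quad\Longrightarrow\quad Q_n(y+e)\le Q_n(y)+O(|e|n^{-5/2}).
\end{equation}

\subsection{The diameter graph}

\begin{lem}\label{lem:active}
For large $n$ there is an antiperiodic sequence of signs $\sigma_j=\pm1$ such that the chords of length $2$ are exactly the main diagonals and the $Z_jZ_{j+h+1}$ with $\sigma_j=1$. Moreover $\sum_j(y_j-\sigma_j)^2=O(n^{-2})$.
\end{lem}

\begin{proof}
The variable $y_j=-y_{j+h}$ ranges over $[-b^*_{j+h},b^*_j]$, an interval of length $2+o(1)$. As a function of this variable, $Q_n$ is a quadratic with leading coefficient $4K(0)/n^2\ge n^{-2}$. Suppose $y_j$ were interior. By~\eqref{eq:local}, the difference quotients towards both endpoints would be at most $O(n^{-5/2})$. But their sum is at least $n^{-2}$. So $y_j$ is an endpoint. With $\sigma_j=\sgn y_j$, Lemmas~\ref{lem:other} and~\ref{lem:sharp} give all claims except the one about main diagonals.

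Suppose that $|\zeta_j|<1$. Increase $p_j$ and $p_{j+h}$ at unit speed. At the same time, move in the direction $U^{[e]}$, where $e=-\sigma/\gamma$ at $j-1$, $j$ and their antipodes, and $e=0$ elsewhere. By~\eqref{eq:cross}, every chord of length $2$ grows at rate at most $O(n^{-5/2})$. Rescaling compensates for this at a cost of $O(n^{-1/2})$ in the derivative of $\log\oD$.

Since $\omega^j\sum_{l\ne j}(Z_j-Z_l)^{-1}=\frac{n-1}2+O(\log n)$, the first motion contributes $2n+O(\log n)$ to that derivative. By~\eqref{eq:change}, the second contributes $2A_n\av{eV}+o(1)\ge-(0.6+o(1))n$. The total is positive, which contradicts maximality.
\end{proof}

To determine $\sigma$ we need two properties of $K$. Note that $K(h-l)=-K(l)$.

\begin{lem}\label{lem:kernel}
The ratio $K(l)/\cos2l\delta$ is nonincreasing for $0\le l<h/2$. If $2l\delta\to x\in(0,\pi/2)$, it tends to $2f(x)-1$, where
\begin{equation}\label{eq:f}
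f(x)=\tfrac12\bigl[(\tfrac\pi2-x)\tan x-\log(2\sin x)\bigr]=\frac1{\cos x}\sum_{m\ge1\text{ odd}}\frac{\cos mx}{m+1}.
\end{equation}
\end{lem}

\begin{proof}
For $0<l<h$, the definitions of $c_m$ and $\Gamma_m$ give
\[
K(l+1)+K(l-1)-2\cos(2\delta)K(l)=-4\sin^2\delta\sum_{m\text{ odd}}\Lambda_m\omega^{ml}=\frac{4\sin^2\delta\cos2l\delta}{\sin^22l\delta}.
\]
Hence $w_l=K(l+1)\cos2l\delta-K(l)\cos2(l+1)\delta$ is nondecreasing for $0\le l<h$. As $w_{h-1-l}=-w_l$, we get $w_l\le0$ for $l\le(h-1)/2$. This is the first claim.

The coefficient $c_m$ is proportional to $G((m-1)\delta)\,G((n-m-1)\delta)$, where $G(x)=x/\sin x$ is log-convex. By its symmetry about $m=h$, it therefore decreases for $3\le m\le h$. Summation by parts then allows us to pass to the limit termwise. The series in~\eqref{eq:f} is the real part of $-\frac12e^{-ix}\log(1-e^{2ix})$, which gives its closed form.
\end{proof}

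\begin{lem}\label{lem:blocks}
For large $n$, the sequence $\sigma$ consists of six runs of constant sign, whose lengths differ by at most one.
\end{lem}

\begin{proof}
Moving $y_j$ to the other endpoint in~\eqref{eq:local} shows that $\sigma_jV_j\ge-o(1)$, since $K(0)=O(\log n)$. So $\sigma_j=\sigma^*(2j\delta)$ outside six windows of length $o(n)$ around the multiples of $h/3$.

Inside the windows $V=o(1)$. By Lemma~\ref{lem:active}, $\|y-\sigma\|_\infty=O(1/n)$ and $\|V-K*\sigma\|_\infty=O(n^{-3/2})$. Since $Q_n(y+e)-Q_n(y)=2\av{eV}+Q_n(e)$, the implication~\eqref{eq:local} gives
\begin{equation}\label{eq:flip}
Q_n(\sigma')\le Q_n(\sigma)+o(n^{-2})
\end{equation}
whenever $\sigma'$ arises from $\sigma$ by changing the signs of at most two antipodal pairs in the windows.

\emph{Each window contains only one sign change.} Suppose that some window contains more. Passing to its antipode if necessary, assume that it starts with $+1$ and ends with $-1$. Let $[a,a']$ be its first run of $-1$. Let $\sigma^0$ be $\sigma$ with this run replaced by $+1$, and let $\sigma'$ be $\sigma$ with this run moved one step to the right. Both changes are made antiperiodically. By translation invariance of $Q_n$,
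\[
Q_n(\sigma')-Q_n(\sigma)=\frac8n\bigl((K*\sigma^0)_a-(K*\sigma^0)_{a'+1}\bigr)
=\frac{16}{n^2}\sum_{j=a}^{a'}\sum_{l=0}^{h-1}K(l)\bigl(\sigma^0_{j+l}-\sigma^0_{j+l+1}\bigr).
\]
Only three windows contribute to each inner sum. The first gives an alternating sum with an odd number of terms, starting with a positive one, over $l=o(n)$. By Lemma~\ref{lem:kernel}, $K$ is decreasing there and tends to infinity uniformly. So this contribution tends to infinity. The other two windows correspond to $l$ near $h/3$ and $2h/3$. There $K$ is bounded and has bounded variation, so they contribute $O(1)$. This contradicts~\eqref{eq:flip}.

\emph{The runs are balanced.} There are now six runs, each of length $h/3+o(n)$, and antipodal runs have equal lengths. Suppose that two adjacent runs have lengths $a$ and $a'$ with $a\ge a'+2$. Transfer one index from the longer to the shorter. Changing the signs at $j$ and $j+h$ changes $Q_n$ by $-16n^{-2}\sigma_j\sum_{l=1}^{h-1}K(l)\sigma_{j+l}$. By $K(h-l)=-K(l)$, in our case this equals
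\[
-\frac{32}{n^2}\sum_{l=a'+1}^{a-1}K(l).
\]
Here $K(l)\to f(\pi/3)-\frac12<-0.3$, which again contradicts~\eqref{eq:flip}.
\end{proof}

\subsection{Uniqueness and symmetry}

\begin{proof}[Proof of Theorem~\ref{thr:graph}]
By Lemma~\ref{lem:active}, any two consecutive main diagonals are joined by exactly one further edge, so the diameter graph is connected. The vertex $j$ has degree $1$ if $(\sigma_{j-1},\sigma_j)=(1,-1)$, degree $3$ if $(\sigma_{j-1},\sigma_j)=(-1,1)$, and degree $2$ otherwise. By Lemma~\ref{lem:blocks} there are three leaves, spaced as evenly as possible. Each is attached to its antipode, which has degree $3$. Deleting the leaves gives a connected $2$-regular graph, that is, $C_{n-3}$.

Let $Z$ and $Z'$ be two maximizers. Relabel $Z'$ cyclically so that it has the same leaves as $Z$, and hence the same $\sigma$. Normalize both as before, and denote differences by a dot, as in $\dot U=U'-U$. Put $D=\sum|\dot\rho|^2$. By Lemma~\ref{lem:fourier} and~\eqref{eq:rho},
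\[
\|\dot U\|_2=O(n^{-1}\sqrt D),\qquad\|\dot g\|_2\le n^{-1/2}\sqrt D,\qquad\|\nabla\dot U\|_2=O(n^{-3/2}\sqrt D).
\]
Subtract the equations $|\zeta_j|=1$ for the two polygons, and likewise the equations $y_j=b^*_j$ for $\sigma_j=1$. By Lemma~\ref{lem:sharp}, this gives $\dot p_j=O(n^{-3/2}|\dot t_j|)$ and
\[
2\sin\delta\,\dot Y^\od_j=\sin\delta\,\nabla\dot t_j-\cos\delta\,(\dot p_j+\dot p_{j+1})+O(n^{-3/2}|\dot v_j|)\qquad(\sigma_j=1).
\]
Hence $\|\dot p\|_2=O(n^{-5/2}\sqrt D)$ and $\|\dot Y^\od\|_2=O(n^{-3/2}\sqrt D)$.

By Lemma~\ref{lem:fourier}, the parts of $\dot\rho$ coming from $\dot p$, from $\dot Y^\od$, and from the frequencies $\pm1$ of $\dot X$ have total squared modulus $O(D/n)$. What remains comes from $\dot t$, which has mean zero, and from the odd frequencies $|m|\ge3$ of $\dot X$. On that part the same lemma gives $\Re\sum\rho^2\ge\frac1{3.1}\sum|\rho|^2$. Therefore $\Re\sum\dot\rho^2\ge D/4$ for large $n$.

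The labelled configurations of diameter at most $2$ form a convex set. So the derivative of $\log\Delta$ at $Z$ in the direction of $Z'$ is nonpositive. Since $\rho$ and $\dot\rho$ are uniformly $o(1)$, Taylor's formula gives
\[
0=\log\Delta(Z')-\log\Delta(Z)\le-\tfrac12\Re\sum\dot\rho^2+o(D)\le-D/8+o(D).
\]
Thus $D=0$ and $Z'=Z$.

Taking for $Z'$ the mirror image of $Z$ shows that $Z$ is invariant under an orientation-reversing isometry. This isometry fixes the centroid, so it is a reflection. If $6\mid n$, the shift by $n/3$ preserves the leaves, and we get $Z_{j+n/3}=e^{2\pi i/3}Z_j$.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:wave}}\label{app:wave}
Let $\psi$ be the digamma function. By partial fractions,
\[
\frac{\pi^2}8Q(\sigma^*)=\sum_{r\ge1\text{ odd}}\frac1{r^2(3r+1)}=\frac{\pi^2}8-\frac32\bigl(\psi(\tfrac23)-\psi(\tfrac12)\bigr)=\log C_*.
\]
By weak compactness, $Q$ attains its maximum at some admissible $\sigma$. The form $Q$ is nonnegative, and among antiperiodic functions it vanishes only on the first harmonics. So $|\sigma|=1$ almost everywhere, since otherwise one of two perturbations $\sigma\pm e$ would do better.

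\medskip\noindent\emph{Reduction to a distance function.}
Let $D(x)$ be the measure of $\{u:\sigma(u+x)\ne\sigma(u)\}$. This function is continuous, even and subadditive. It satisfies $D(\pi/2)=\frac12$ and $1-2D(x)=\sum_m|\hat\sigma(m)|^2\cos mx$. For $\sigma^*$ it equals $3x/\pi$ on $[0,\pi/3]$ and $2-3x/\pi$ on $[\pi/3,\pi/2]$. Let $\eta$ be $D$ minus this function. Subadditivity of $D$ gives
\begin{equation}\label{eq:sub}
\Xi(x):=2\int_0^x\eta-x\eta(x)\ge0\quad(0\le x\le\tfrac\pi3),\qquad
\eta(\tfrac\pi2-x)\le\eta(x)\quad(0\le x\le\tfrac\pi6).
\end{equation}
For a real parameter $\mu$, put $w(x)=(f(x)-\mu)\cos x$. By~\eqref{eq:f},
\begin{equation}\label{eq:diff}
Q(\sigma^*)-Q(\sigma)=\frac8\pi\int_0^{\pi/2}w\eta+(1-2\mu)|\hat\sigma(1)|^2.
\end{equation}
The function $f$ is strictly decreasing, since $f'(\frac\pi2-x)=-(\tan x-x)/(2\sin^2x)$. We have $f(\pi/6)\approx0.3023$, $f(\pi/3)\approx0.1788$ and $f(\pi/2)\approx0.1534$.

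\medskip\noindent\emph{Choice of $\mu$.}
Let $\beta(x)=x$ on $[0,\pi/3]$ and $\beta(x)=\pi/2-x$ on $(\pi/3,\pi/2]$. Choose $\mu$ so that $\int_0^{\pi/2}w\beta=0$. We claim that $f(\pi/3)<\mu<\frac12$. The lower bound holds because
\[
\int_0^{\pi/2}\bigl(f-f(\tfrac\pi3)\bigr)\beta\cos x\,dx\ge\int_0^{\pi/6}x(0.12\cos x-0.03\sin x)\,dx>0.
\]
For the upper bound, \eqref{eq:f} gives $\int_0^{\pi/2}(f-\frac12)\cos^2x\,dx=0$. The function $f-\frac12$ changes sign once, at some $x_0<\pi/6$. The ratio $\beta/\cos x$ is below its value at $x_0$ for $x<x_0$, and above it for $x>x_0$. Hence $\int_0^{\pi/2}(f-\frac12)\beta\cos x\,dx<0$, and $\mu<\frac12$.

In particular $w<0$ on $[\pi/3,\pi/2)$. Let $\tilde w(x)=w(x)+w(\pi/2-x)$ on $(0,\pi/6]$, and $\tilde w=w$ on $(\pi/6,\pi/3]$. Put
\[
J(x)=\int_0^xu\,\tilde w(u)\,du,\qquad M(x)=2J(x)-x^2\tilde w(x).
\]
Then $J(\pi/3)=0$ and $M/x^3=-(J/x^2)'$. So~\eqref{eq:sub} and Fubini's theorem give
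\begin{equation}\label{eq:cert}
\int_0^{\pi/2}w\eta\ge\int_0^{\pi/3}\tilde w\eta=\int_0^{\pi/3}\frac{M(x)}{x^3}\,\Xi(x)\,dx.
\end{equation}

\medskip\noindent\emph{Positivity of $M$.}
We have $M(0+)=0$, and $M'=-x^2\tilde w'$ away from $\pi/6$. For $x<\pi/6$,
\[
-\tilde w'(x)=\frac{\cot x+x-\pi/2}{2\cos x}-\frac{\tan x-x}{2\sin x}+(f(x)-\mu)\sin x+\bigl(\mu-f(\tfrac\pi2-x)\bigr)\cos x.
\]
The last two terms have nonnegative sum, since $\cos x\ge\sin x$ and both $\mu$ and $f(x)$ exceed $f(\pi/2-x)$. As $\cot x+x\ge1/x$, we get
\[
-\tilde w'(x)\ge\frac1{2x}-\frac\pi4-0.08>0.
\]
Hence $M>0$ on $(0,\pi/6]$, and integration gives $M(\pi/6)\ge0.09(\pi/6)^2$.

Now let $\pi/6<x<\pi/3$. If $w(x)\le0$, then $J(x)=-\int_x^{\pi/3}uw(u)\,du>0$, so $M(x)>0$. If $w(x)>0$, then $w$ decreases on $[\pi/6,x]$ and $\mu<f(\pi/6)$, so that $|w(\pi/3)|<0.07$. In that case $M(x)\ge M(\pi/6)-(\pi/6)^2|w(\pi/3)|>0$.

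\medskip\noindent\emph{Conclusion.}
By~\eqref{eq:sub}, \eqref{eq:diff} and~\eqref{eq:cert}, $Q(\sigma)\le Q(\sigma^*)$. Equality forces $\Xi=0$, so $\eta(x)=cx$ on $[0,\pi/3]$. It also forces $\eta(\pi/2-x)=\eta(x)$ on $[0,\pi/6]$. Taking $x=\pi/6$ gives $c=0$, so $\eta=0$. Thus $|\hat\sigma(3)|=2/\pi$, which for $|\sigma|\le1$ is possible only if $\sigma$ is a translate of $\sigma^*$.\qed

\end{document}
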